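\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbf G}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dloc}{d_{\rm loc}}
\newcommand{\BP}{\operatorname{BP}}
\newcommand{\supp}{\operatorname{supp}}

\title{Sparse random graphs converge locally-globally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the configuration model converges in the local-global sense whenever its degree distribution converges together with its mean. In particular, random regular graphs and sparse Erd\H os--R\'enyi graphs converge locally-globally. Their normalised minimum bisection has a limit, and so does the free energy of every finite spin system with positive weights. No convexity is assumed. For regular graphs we characterise the limit by a belief propagation criterion, and we show that the quenched entropy of an invariant process is either $-\infty$ or equal to its annealed entropy. This proves a conjecture of Backhausz, Bordenave and Szegedy.
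\end{abstract}

\section{Introduction}

Let $\Gamma_n$ be the configuration model on $n$ vertices: each vertex has a prescribed number of half-edges, and these are paired uniformly at random. We assume that the empirical degree distribution $\mu_n$ satisfies
\begin{equation}\label{deg}
\mu_n(j)\to\mu(j)\quad(j\ge0),\qquad \sum_j j\mu_n(j)\to\sum_j j\mu(j)\in(0,\infty).
\end{equation}
Under this assumption Bertoin and Sidoravicius \cite{BS} found the limiting empirical distribution of the shapes of the finite clusters. Such local information does not determine the global structure of a large cluster. For example, it does not distinguish a random regular graph from a random bipartite regular graph.

Bollob\'as and Riordan \cite{BR} and Hatami, Lov\'asz and Szegedy \cite{HLS} developed a notion of convergence that does see global structure. For a finite multigraph $\Gamma$ and a vertex colouring $c:V(\Gamma)\to[k]$, let $P_\ell(\Gamma,c)$ be the law of the coloured ball of radius $\ell$ around a uniform vertex. Put
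\[
Q_{\ell,k}(\Gamma)=\{P_\ell(\Gamma,c):\ c:V(\Gamma)\to[k]\}.
\]
A sequence of graphs converges \emph{locally-globally} if, for all $\ell$ and $k$, these sets converge in the Hausdorff metric induced by total variation.

\begin{theorem}\label{main}
Assume \eqref{deg} and fix $\ell,k\ge1$.
\begin{enumerate}
\item[(i)] $Q_{\ell,k}(\Gamma_n)$ converges in probability to a compact set $Q_{\ell,k}(\mu)$ that depends only on $\mu,\ell,k$.
\item[(ii)] For every real function $\Psi$ that is Lipschitz in total variation,
\[
\frac1n\log\sum_{c:V(\Gamma_n)\to[k]}\exp\big(n\Psi(P_\ell(\Gamma_n,c))\big)
\]
converges in probability to a constant that depends only on $\mu,\ell,k,\Psi$.
\end{enumerate}
Deviations of any fixed size have exponentially small probability, so the convergence is almost sure under any coupling. The same holds for uniform simple graphs with these degrees if $\sum_jj^2\mu_n(j)$ is bounded, in particular for random regular graphs. Statements (i) and (ii) also hold for $G(n,\lambda/n)$, for every $\lambda>0$.
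\end{theorem}

\begin{corollary}\label{bis}
In all these models the minimum bisection divided by $n$ converges in probability to a constant. So does
\[
\frac1n\log\sum_c\prod_v a(c_v)\prod_{uv\in E}J(c_u,c_v)
\]
for every positive vector $a$ and every symmetric matrix $J$ with positive entries (right convergence).
\end{corollary}

For regular graphs we prove more. Let $\omega$ be an automorphism-invariant random colouring of the vertices of the $d$-regular tree with finitely many colours. Consider the median number of colourings of a random $d$-regular graph whose local statistics approximate $\omega$. Let $\overline h(\omega)$ and $\underline h(\omega)$ be its upper and lower exponential growth rates, where first $n\to\infty$ and then the approximation is made exact \cite{BBS}. The first moment bound of \cite{BBS} says that $\overline h(\omega)\le\Sigma(\omega):=\lim_k\Sigma_k(\omega)$, where
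\[
\Sigma_k(\omega)=H(\text{colours within distance $k$ of a vertex})-\tfrac d2H(\text{colours within distance $k-1$ of an edge}).
\]

\begin{theorem}\label{ent}
For every $d\ge3$ and every $\omega$ we have $\underline h(\omega)=\overline h(\omega)$. The common value is either $\Sigma(\omega)$ or $-\infty$.
\end{theorem}

Theorem~\ref{crit} below says which alternative holds, by a criterion that does not involve finite graphs. Corollary~\ref{var} gives the resulting variational formula for the free energy.

\paragraph{Previous results.}
Whether sparse random graphs converge in these senses has been a central question of sparse graph limit theory; see \cite{BR,HLS,BCG,BBS}. The most general positive results use the interpolation method, which needs a convexity property of the model. They include the independence ratio and the maximum cut (Bayati, Gamarnik and Tetali \cite{BGT}), right convergence for a class of target graphs (Gamarnik \cite{G14}), concave graph parameters for prescribed degrees (Salez \cite{Sal}), and the maximum bisection (Huang \cite{Hu}). Some ferromagnetic models can be treated by other means \cite{DM}.

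For the minimum bisection, the asymptotics for large degree are known \cite{DMS}. Convergence at fixed degree is listed as open in the recent note \cite{G26}. Non-convex Gaussian mean-field models were recently solved by Chen, Ho and Issa \cite{CHI}; that result does not cover graphs of fixed average degree.

Processes that can be modelled on random regular graphs were introduced by Backhausz and Szegedy \cite{BaS}. The equality $\underline h=\overline h$ is Conjecture~1.4 of Backhausz, Bordenave and Szegedy \cite{BBS}, who proved $\underline h=\overline h=\Sigma$ under a second moment condition. Shriver \cite{Shr} has related results for the permutation model, including the dichotomy for the free-boundary Ising state.

\paragraph{The method.}
Suppose that a colouring statistic occurs in the random graph along some sequence of sizes. We show that it occurs at all large sizes, in three steps.
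\begin{enumerate}
\item We rewire a small fraction of the edges so that the colouring becomes, locally, an \emph{exact} Markov process on a larger alphabet. The rewired graph has small relative entropy with respect to the uniform one (Section~\ref{secA}).
\item From a belief propagation fixed point of this Markov process with Bethe value $\beta$, we construct a local recolouring that exists in a uniform graph with probability at most about $e^{-\beta n}$ (Section~\ref{secB}). Hence all fixed points have small Bethe value.
\item The cavity bound for planted models then produces the statistic at every large size (Section~\ref{secC}).
\end{enumerate}
The first two steps are the main new ingredients. The first uses the idea of Otto and Villani \cite{OV} and of Biane and Voiculescu \cite{BV} of bounding a transport cost along a path that decreases relative entropy. The second uses a monotonicity of the Bethe functional familiar from spatial coupling \cite{KYMP}, and it proves endogeny in the sense of \cite{AB}. The third adapts the scheme of Aizenman, Sims and Starr \cite{ASS} as it is used in \cite{CKPZ}, with the pinning argument of \cite{Mon,CKPZ}. The counting in Section~\ref{secP} follows Bowen \cite{Bow} and Bordenave and Caputo \cite{BC}.

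\section{Colourings and entropy}\label{secP}

We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy, and $\|\cdot\|$ for the Euclidean norm. ``Whp'' means with probability tending to one.

\paragraph{Matchings.}
Fix $d\ge2$ and let $dn$ be even. A \emph{half-edge} is a pair $h=(v,i)\in[n]\times[d]$, with vertex $v$ and \emph{port} $i$. Let $\mathcal M_n$ be the set of perfect matchings of the half-edges, and let $\G_n$ be uniform on $\mathcal M_n$. We write $Gh$ for the partner of $h$ in $G$, and $\dist(G,G')$ for the fraction of half-edges with $Gh\ne G'h$.

For a random matching $G$, let $\KL(G)$ be the relative entropy of its law with respect to the uniform law. For every set $\mathcal A$,
\begin{equation}\label{dp}
\P(G\in\mathcal A)\,\log\frac1{\P(\G_n\in\mathcal A)}\le\KL(G)+\log2 .
\end{equation}
If $\phi$ is $1$-Lipschitz for $\dist$, the switching form of Azuma's inequality \cite[Theorem 2.19]{Wor} gives
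\begin{equation}\label{az}
\P(|\phi(\G_n)-\E\phi(\G_n)|\ge t)\le2e^{-nt^2/16}.
\end{equation}
Taking $\phi=\dist(\cdot,\mathcal A_n)$, we obtain
\begin{equation}\label{blow}
\P(\G_n\in\mathcal A_n)\ge e^{-bn}\quad\Longrightarrow\quad\dist(\G_n,\mathcal A_n)\le4\sqrt b+o(1)\ \text{ whp}.
\end{equation}

We also use the following \emph{restriction coupling}. Let $S'\subset S$ have even sizes. Take a uniform matching of $S$, keep the pairs inside $S'$, and match the rest of $S'$ uniformly. By symmetry the result is a uniform matching of $S'$, and only $O(|S\setminus S'|)$ pairs have changed. The same works for uniform bijections between two sets.

\paragraph{Models.}
Let $A$ be a finite alphabet. A \emph{colouring} is a map $\sigma$ from the half-edges to $A$, and $\sigma(v)\in A^d$ lists the colours at $v$. A \emph{model} is a pair $(p,\nu)$, where $p$ is a law on $A^d$ and $\nu$ is a symmetric law on $A^2$ whose marginal $q$ is the average of the $d$ marginals of $p$. Put
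\[
F(p,\nu)=H(p)-\tfrac d2D(\nu\|q\otimes q).
\]
The \emph{statistics} of $(G,\sigma)$ are the model formed by the empirical laws of $\sigma(v)$ and of $(\sigma(h),\sigma(Gh))$. If some pair has statistics $(p,\nu)$, then
\begin{equation}\label{count}
\#\{(G,\sigma)\text{ with statistics }(p,\nu)\}=|\mathcal M_n|\,e^{nF(p,\nu)+O(\log n)} .
\end{equation}
Indeed, by Stirling's formula there are $e^{nH(p)+O(\log n)}$ choices of $\sigma$. For each of them a uniform matching produces $\nu$ with probability $\exp\{dn(H(\nu)/2-H(q))+O(\log n)\}$. There are only polynomially many possible statistics.

\paragraph{Refinements.}
The \emph{$k$-view} of a half-edge describes what lies behind it:
\[
T_0(h)=\sigma(h),\qquad T_{k+1}(v,i)=\big(i,\ \sigma(v),\ (T_k(G(v,j)))_{j\ne i}\big).
\]
It determines the views of smaller depth. The \emph{$k$-th refinement} of $\sigma$ is the colouring
\[
\sigma^{(k)}(h)=(T_k(h),T_k(Gh)).
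\]
Let $\tau$ be any colouring by pairs of $k$-views. Call it \emph{consistent at a vertex} $v$ if $\tau(v)$ is a possible value of $\sigma^{(k)}(v)$. Call it \emph{consistent at an edge} if $\tau(Gh)$ is the pair $\tau(h)$ reversed. The $0$-view contained in the first entry of $\tau(h)$ defines an underlying colouring $\sigma$.

\begin{lemma}\label{rigid}
If $\tau$ is consistent at all vertices and edges within distance $k+1$ of $v$, then $\tau(v)=\sigma^{(k)}(v)$.
\end{lemma}

\begin{proof}
Let $\tilde T_j(h)$ be the $j$-view contained in the first entry of $\tau(h)$. Consistency at edges says that the second entry is $\tilde T_k(Gh)$. Consistency at vertices then says that the $\tilde T_j$ satisfy the recursion that defines the $T_j$. Induct on $j$.
\end{proof}

\paragraph{Processes.}
Consider rooted $d$-regular trees whose half-edges carry ports and colours. On such a tree, $o$ denotes the root, $h$ a uniformly chosen half-edge at $o$, and $Gh$ the other half of its edge. The \emph{half-tree behind} a half-edge is the side of its edge that contains it. A \emph{process} $X$ is a law on these trees under which the tree seen from $h$ and the tree seen from $Gh$ have the same distribution. Processes form a compact space. A finite pair $(G,\sigma)$ defines a process $\mathcal L(G,\sigma)$, namely its universal cover rooted at a uniform vertex.

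Let $p_k,\nu_k,q_k$ be the laws under $X$ of $\sigma^{(k)}(o)$, of $(\sigma^{(k)}(h),\sigma^{(k)}(Gh))$, and of $\sigma^{(k)}(h)$. Define
\[
F_k(X)=F(p_k,\nu_k)=H(p_k)-\tfrac d2H(q_k),\qquad f(X)=\inf_kF_k(X).
\]
The function $f$ is upper semicontinuous. We metrise processes by $\dloc(X,X')=\sum_kc_k\|p_k(X)-p_k(X')\|_{\rm TV}$, with summable weights $c_k>0$ so small that
\begin{equation}\label{lip}
\dloc(\mathcal L(G,\sigma),\mathcal L(G',\sigma))\le\dist(G,G').
\end{equation}
Let $N_\delta(G,X)$ be the number of colourings $\sigma$ with $\dloc(\mathcal L(G,\sigma),X)<\delta$.

By \eqref{count} and Lemma~\ref{rigid}, the set of pairs with the same $p_k$ as a given pair has size $|\mathcal M_n|e^{nF_k+O_k(\log n)}$. Hence for all $X$, $k$ and $\eta>0$ there is $\delta>0$ such that, for large $n$,
\begin{equation}\label{first}
\E N_\delta(\G_n,X)\le e^{n(F_k(X)+\eta)} .
\end{equation}

For random pairs, possibly defined only along a subsequence of $n$, we write $(G_n,\sigma_n)\to X$ if $\mathcal L(G_n,\sigma_n)\to X$ in probability. Put
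\[
\mathcal H(G_n,\sigma_n)=\frac{H(G_n,\sigma_n)-\log|\mathcal M_n|}n=\frac{H(\sigma_n\mid G_n)-\KL(G_n)}n .
\]
Call $G_n$ \emph{tree-like} if, for each $\ell$, the fraction of vertices on cycles of length at most $\ell$ tends to $0$ in probability.

\begin{lemma}\label{basic}
(i) If $(G_n,\sigma_n)\to X$, then $F_k(X)$ decreases to $f(X)$ and $\limsup\mathcal H(G_n,\sigma_n)\le f(X)$. Some other sequence of random pairs, with the same sizes, converges to $X$ and has $\mathcal H\to f(X)$.

(ii) If $\KL(G_n)=O(n)$, and in particular if $\liminf\mathcal H(G_n,\sigma_n)>-\infty$, then $G_n$ is tree-like.
\end{lemma}

\begin{proof}
(i) Choose deterministic pairs converging to $X$. The sets of pairs that share their $p_k$ decrease with $k$, so $F_k(X)$ decreases. The uniform laws on these sets, with $k\to\infty$ slowly, give the second sequence. For the upper bound, $(G_n,\sigma_n)$ lies whp in the set counted by \eqref{first}, and it always lies in a set of size $|\mathcal M_n||A|^{dn}$.

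(ii) If $\eta n$ vertices lie on cycles of length at most $\ell$, then there are $j=\lfloor\eta'n\rfloor$ disjoint such cycles, for any small enough $\eta'=\eta'(\eta,\ell,d)>0$. The expected number of such families in $\G_n$ is at most $C^j/j!$, which is superexponentially small. Apply \eqref{dp}.
\end{proof}

\paragraph{Markov processes.}
Given a model and $a\in\supp q$, define a law $\Lambda_a$ of the half-tree behind a half-edge of colour $a$ as follows. Draw a uniform port $i$ and vertex colours $W\sim p$, conditioned jointly on $W_i=a$. Independently for each $j\ne i$, draw $b_j\sim\nu(W_j,\cdot)/q(W_j)$ and attach a half-tree of law $\Lambda_{b_j}$ at port $j$. The \emph{Markov process} $Y(p,\nu)$ is obtained by drawing $W\sim p$ at the root and attaching half-trees in this way at all $d$ ports.

\section{Belief propagation and the criterion}

Call a model \emph{positive} if $\nu>0$ on $A^2$. No condition is imposed on $p$. Fix a positive model and put $\psi(a,b)=\nu(a,b)/(q(a)q(b))$.

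An observation of a colour $a\sim q$ is described by the law $\pi$ of the resulting posterior distribution. Let $\Pi$ be the compact set of all such laws, that is, of the probability measures on the simplex over $A$ with mean $q$. We call its elements \emph{channels}. The output of $\pi$ on input $a$ is a point $x$ of the simplex with law $x(a)q(a)^{-1}\pi(dx)$.

Write $\pi\preceq\pi'$ if the output of $\pi$ can be simulated from that of $\pi'$. By Blackwell's theorem \cite{Bla}, this holds exactly when $\int g\,d\pi\le\int g\,d\pi'$ for all continuous convex $g$. So the order is closed and is preserved by mixtures, and increasing sequences converge. The least channel is $\delta_q$. The greatest is the channel $\iota$ that reveals $a$.

Put $\chi(\pi)=\int\|x\|^2\pi(dx)$. Suppose that $x$ and $x'$ are the posteriors given an observation and given a finer observation, with laws $\pi$ and $\pi'$. Then
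\begin{equation}\label{pyth}
\E\|x-x'\|^2=\chi(\pi')-\chi(\pi).
\end{equation}

Let $(\psi x)(a)=\sum_b\psi(a,b)x(b)$, so that $\psi q=1$. For $J\subset[d]$, $i\notin J$, and points $x,y,x_j$ of the simplex, define
\begin{gather*}
z_e(x,y)=\sum_ay(a)(\psi x)(a),\qquad z_J=\sum_wp(w)\prod_{j\in J}(\psi x_j)(w_j),\\
y_{i,J}(a)=\frac1{z_J}\sum_{w:\,w_i=a}p(w)\prod_{j\in J}(\psi x_j)(w_j).
\end{gather*}
The \emph{belief propagation map} $\Phi:\Pi\to\Pi$ is given by
\[
\int g\,d(\Phi\pi)=\frac1d\sum_{i=1}^d\int z_{[d]\setminus i}\;g(y_{i,[d]\setminus i})\,d\pi^{\otimes(d-1)} .
\]
In the construction of $\Lambda_a$, it is the channel that shows the port $i$ and the outputs of $\pi$ on the colours $b_j$. Thus $\Phi$ is monotone, and it is clearly continuous. Define
\begin{gather*}
\mathcal E(\pi,\pi')=\int z_e\log z_e\,d\pi\,d\pi',\qquad V_J(\pi)=\int z_J\log z_J\,d\pi^{\otimes J},\\
\mathcal B(\pi)=V_{[d]}(\pi)-\tfrac d2\mathcal E(\pi,\pi),\qquad \beta(p,\nu)=\max\{\mathcal B(\pi):\pi\in\Pi,\ \Phi\pi=\pi\}.
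\end{gather*}
We call $\mathcal B$ the \emph{Bethe functional}. Finally, let $\Phi_t\pi=(1-t)\Phi\pi+t\iota$.

\begin{lemma}\label{mono}
Suppose that $\pi\preceq\Phi\pi$ and $0\le t<1$. Then $\Phi_t^k\pi$ increases to a fixed point $\pi_t$ of $\Phi_t$. The map $t\mapsto\pi_t$ is increasing, and $\mathcal B(\pi_t)\ge\mathcal B(\pi)-Ct$, where $C$ depends only on the model.
\end{lemma}

\begin{proof}
Everything except the last inequality follows from monotonicity and continuity.

The number $\mathcal E(\pi,\rho)$ is the mutual information between the outputs of $\pi$ on $a$ and of $\rho$ on $b$, where $(a,b)\sim\nu$. If $\pi\preceq\pi'$ and $\rho\preceq\rho'$, the four outputs can be placed in a Markov chain $x-x'-a-b-y'-y$. By data processing,
\begin{equation}\label{super}
\mathcal E(\pi'-\pi,\rho'-\rho)=I(x';y'\mid x)-I(x';y\mid x)\ge0 .
\end{equation}

Let $\rho\preceq\rho'=\Phi_t\rho$ be two consecutive iterates, and let $\rho_s=(1-s)\rho+s\rho'$. We have $z_{[d]}=z_{[d]\setminus i}\,z_e(x_i,y_{i,[d]\setminus i})$, and $z_e(\cdot,y)$ has mean one under every channel. Differentiating each of the $d$ factors of $\rho_s^{\otimes d}$ therefore gives
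\[
\partial_sV_{[d]}(\rho_s)=d\cdot\mathcal E(\rho'-\rho,\Phi\rho_s).
\]
Put $\mathcal B_t(\rho)=(1-t)V_{[d]}(\rho)+td\,\mathcal E(\rho,\iota)-\frac d2\mathcal E(\rho,\rho)$. Then
\[
\partial_s\mathcal B_t(\rho_s)=d\cdot\mathcal E(\rho'-\rho,\ \Phi_t\rho_s-\rho_s).
\]
This is nonnegative by \eqref{super}, because $\rho_s\preceq\rho'\preceq\Phi_t\rho_s$. So $\mathcal B_t$ increases along the iteration. Since $|\mathcal B_t-\mathcal B|=O(t)$, the claim follows.
\end{proof}

The case $t=0$ shows that fixed points exist and that
\begin{equation}\label{sub}
\pi\preceq\Phi\pi\quad\Longrightarrow\quad\mathcal B(\pi)\le\beta(p,\nu).
\end{equation}
In particular $\beta\ge\mathcal B(\delta_q)=0$.

For a process $X$, let $\nu_r^\varepsilon=(1-\varepsilon)\nu_r+\varepsilon\,q_r\otimes q_r$. Then $(p_r,\nu_r^\varepsilon)$ is a positive model on the alphabet $\supp q_r$. Put
\[
\beta_r(X)=\sup_{0<\varepsilon<1}\beta(p_r,\nu_r^\varepsilon).
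\]

\begin{theorem}\label{crit}
For a process $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] For every $\delta>0$, $\ \limsup_n\P(N_\delta(\G_n,X)>0)>0$.
\item[(b)] $\beta_r(X)\to0$ as $r\to\infty$.
\item[(c)] $f(X)\ge0$, and for all $\delta,\eta>0$ we have $N_\delta(\G_n,X)\ge e^{n(f(X)-\eta)}$ whp.
\end{enumerate}
\end{theorem}

We deduce this from three propositions, proved in the next three sections. The first two apply along arbitrary subsequences of $n$.

\begin{proposition}[Rewiring]\label{A}
Suppose that $(G_n,\sigma_n)\to X$ and $\liminf\mathcal H(G_n,\sigma_n)\ge s>-\infty$. Let $r\ge1$ satisfy $F_r(X)-f(X)\le1$. Then there are random matchings $G_n'$ with
\[
\dist(G_n,G_n')\le16\sqrt{F_r(X)-f(X)}+o(1),\qquad \liminf\mathcal H(G_n',\sigma_n)\ge s,
\]
such that $G_n'$, coloured by the $r$-th refinement of $\sigma_n$, converges to $Y(p_r,\nu_r)$.
\end{proposition}

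\begin{proposition}[Entropy cost of a Markov colouring]\label{B}
If $(p,\nu)$ is positive and $(G_n,W_n)\to Y(p,\nu)$, then $\liminf\KL(G_n)/n\ge\beta(p,\nu)$.
\end{proposition}

\begin{proposition}[Cavity bound]\label{C}
Let $(p,\nu)$ be positive and let $\eta>0$. For all large $n$, the following has probability at least $e^{-n(\beta(p,\nu)+\eta)}$. The matching $\G_n$ has at least $e^{n(F(p,\nu)-\eta)}$ colourings $W\in(\supp p)^n$ whose statistics are within $\eta$ of $(p,\nu)$ in total variation.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{crit}]
We drop $X$ from the notation $N_\delta$. Clearly (c) implies (a).

\emph{(a) implies (b) and $f(X)\ge0$.} Let $s$ be the supremum of all $u\ge0$ such that
\[
\limsup_n\P(N_\delta(\G_n)\ge e^{un})>0\quad\text{for every }\delta>0 .
\]
By \eqref{blow}, \eqref{lip} and a diagonal argument, there are a subsequence and $\delta_n\to0$ along which $N_{\delta_n}(\G_n)\ge e^{(s-\delta_n)n}$ whp. Let $\sigma_n$ be uniform among these colourings, and arbitrary if there are none. Then $(\G_n,\sigma_n)\to X$ and $\liminf\mathcal H(\G_n,\sigma_n)\ge s$. Lemma~\ref{basic} gives $F_r(X)\downarrow f(X)\ge s\ge0$.

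Fix $\eta>0$. By the definition of $s$, there is $\delta>0$ such that $N_\delta(\G_n)<e^{(s+\eta)n}$ whp. For every large $r$, Proposition~\ref{A} gives $G_n'$ with $\dist(\G_n,G_n')\le\delta/3+o(1)$. By \eqref{lip}, whp $\sigma_n$ is one of the colourings counted by $N_{\delta/2}(G_n')$, and
\[
N_{\delta/2}(G_n')\le N_\delta(\G_n)<e^{(s+\eta)n}.
\]
Hence $H(\sigma_n\mid G_n')\le(s+\eta+o(1))n$, and so
\begin{equation}\label{small}
\KL(G_n')=H(\sigma_n\mid G_n')-n\mathcal H(G_n',\sigma_n)\le(\eta+o(1))n .
\end{equation}

Let $W_n$ be the $r$-th refinement of $\sigma_n$ on $G_n'$, altered on $o(n)$ half-edges so that it takes values in $\supp q_r$. Cut each edge of $G_n'$ independently with probability $\varepsilon$, and rematch the cut half-edges uniformly. Call the result $G_n''$. This operation preserves the uniform law, so $\KL(G_n'')\le\KL(G_n')$.

Explore $(G_n'',W_n)$ from a uniform vertex; recall that $G_n'$ is tree-like. At each new edge, with probability $1-\varepsilon$ we continue in $G_n'$. Otherwise we jump to an asymptotically uniform half-edge, whose half-tree has limiting law $\sum_bq_r(b)\Lambda_b$. Explorations from two uniform vertices are asymptotically independent. Thus $(G_n'',W_n)\to Y(p_r,\nu_r^\varepsilon)$. Proposition~\ref{B} and \eqref{small} give $\beta(p_r,\nu_r^\varepsilon)\le\eta$. This holds for all large $r$ and all $\varepsilon$, which proves (b).

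\emph{(b) implies (c).} Fix $\delta,\eta>0$. Choose $r$ with $\sum_{k>r}c_k<\delta/4$ and $4\sqrt{\beta_r(X)}<\delta/2$. Apply Proposition~\ref{C} to $(p_r,\nu_r^\varepsilon)$ with accuracy $\varepsilon$. Each resulting colouring $W$ is consistent at all vertices, and at all but a fraction $2\varepsilon$ of the edges. By Lemma~\ref{rigid}, its underlying colouring $\sigma$ satisfies $\sigma^{(r)}(v)=W(v)$ at all but $O_r(\varepsilon)n$ vertices.

For small $\varepsilon$ it follows that $\dloc(\mathcal L(\G_n,\sigma),X)<\delta/2$, and that the map $W\mapsto\sigma$ is at most $e^{\eta n/2}$-to-one. Also $F(p_r,\nu_r^\varepsilon)\to F_r(X)$ as $\varepsilon\to0$. So for small $\varepsilon$ and all large $n$,
\[
\P\big(N_{\delta/2}(\G_n)\ge e^{n(F_r(X)-\eta)}\big)\ge e^{-n(\beta_r(X)+\varepsilon)} .
\]
By \eqref{blow} and \eqref{lip}, $N_\delta(\G_n)\ge e^{n(F_r(X)-\eta)}>0$ whp. In particular (a) holds, so $f(X)\ge0$. Since $F_r\ge f$, we obtain (c).
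\end{proof}

\section{Rewiring to a Markov process}\label{secA}

Fix $r\ge1$. For a process $X$ and $k\ge r$, put
\[
\Delta(X)=F_r(X)-f(X),\qquad I_k(X)=I\big(T_k(h);T_k(Gh)\mid\sigma^{(r)}(h)\big).
\]
We show that a positive $\Delta$ forces dependence across an edge, and that such dependence lets us gain entropy by switchings. It is essential that the constants do not depend on $r$.

\begin{lemma}\label{lsi}
$\Delta(X)\le d\,\sup_kI_k(X)$.
\end{lemma}

\begin{proof}
Let $k\ge r$. Write $R_i=T_k(G(o,i))$, $R=T_k(Gh)$ and $E=\sigma^{(r)}(h)$. The pair $(\sigma^{(r)}(o,i),T_{k+1}(o,i))$ determines the port $i$, the value $\sigma^{(r)}(o)$, and all $R_j$ with $j\ne i$. Therefore
\begin{align*}
H(\sigma^{(k)}(o)\mid\sigma^{(r)}(o))&\ge\sum_iH\big(R_i\mid\sigma^{(r)}(o),(R_j)_{j\ne i}\big)\\
&\ge d\,H(R\mid E,T_{k+1}(h))\ \ge\ d\,H(R\mid E)-d\,I_{k+1}.
\end{align*}
By the symmetry between $h$ and $Gh$, we have $H(\sigma^{(k)}(h)\mid E)\le2H(R\mid E)$. Subtracting $d/2$ times this inequality gives $F_k-F_r\ge-d\,I_{k+1}$.
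\end{proof}

\begin{lemma}\label{switch}
Let $(G_n,\sigma_n)\to X$ with $\liminf\mathcal H(G_n,\sigma_n)\ge s>-\infty$. Suppose that $I_k(X)>(e^a-1)^2$ for some $k\ge r$ and $a>0$. Then for small $\gamma>0$ there are random matchings $G_n'$ and a process $X'$ such that $(G_n',\sigma_n)\to X'$ and
\begin{gather*}
\dist(G_n,G_n')\le4\gamma/d,\qquad p_r(X')=p_r(X),\\
\liminf\mathcal H(G_n',\sigma_n)\ge s,\qquad f(X')\ge f(X)+a\gamma .
\end{gather*}
\end{lemma}

\begin{proof}
There are $k$-views $x,x'$ with the same $r$-view, and $k$-views $y,y'$ with the same $r$-view, such that
\begin{equation}\label{cross}
q_k(x,y)\,q_k(x',y')>e^a\,q_k(x,y')\,q_k(x',y).
\end{equation}
Otherwise the two products would always be within a factor $e^a$ of each other. Summing over $x',y'$ would then show that, given $\sigma^{(r)}(h)$, the density of $(T_k(h),T_k(Gh))$ with respect to the product of its marginals lies in $[e^{-a},e^a]$. Relative entropy is at most the chi-square divergence, so this would give $I_k\le(e^a-1)^2$.

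\emph{The operation.} Call $\sigma^{(k)}(h)$ the \emph{type} of $h$. Call a pair $(G,\sigma)$ \emph{good} if its empirical law of types is within $\gamma$ of $q_k$, and at most $\gamma n$ vertices are within distance $k+1$ of a cycle of length at most $2k+2$. By Lemma~\ref{basic}(ii), our pair is good whp. If it is not good, do nothing.

If it is good, let $m=\lfloor\gamma n\rfloor$. Choose uniformly a list $\mathbf h=(h_1,h_1',\dots,h_m,h_m')$ of half-edges on $2m$ distinct edges, with every $h_j$ of type $(x,y)$ and every $h_j'$ of type $(x',y')$. Obtain $G'$ by exchanging the partners of $h_j$ and $h_j'$, for each $j$. Then $\dist(G,G')\le4\gamma/d$. The colouring $\sigma^{(r)}$ is still consistent on $G'$, so by Lemma~\ref{rigid} the $r$-th refinement is unchanged.

\emph{The limit.} Explore a ball of fixed radius around a uniform vertex of $G_n'$, uncovering the list only as needed. A half-edge of type $(x,y)$ that we meet is one of the $h_j$ with limiting probability $\gamma/(d\,q_k(x,y))$, and similarly for the type $(x',y')$. Different edges behave asymptotically independently. When we meet a listed half-edge, its companion in the list is asymptotically uniform among the half-edges of the other type. Whp the companion is far from everything seen so far. Its surroundings in $(G_n,\sigma_n)$ converge in law to an independent sample of $X$ conditioned on that type.

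Since $G_n$ is tree-like, this describes the limit law of the ball in terms of $X$, $\gamma$ and the four views alone. The same exploration from two uniform vertices gives independent limits. Hence $(G_n',\sigma_n)\to X'$, where \emph{$X'$ does not depend on the choice of the tree-like sequence converging to $X$}.

\emph{The entropy.} Condition on the pair being good. Implicit constants may depend on $d$, $k$ and $X$. Since $(G',\mathbf h)$ determines $G$,
\[
H(G',\sigma)=H(G,\sigma)+H(\mathbf h\mid G,\sigma)-H(\mathbf h\mid G',\sigma).
\]
Counting lists gives
\[
H(\mathbf h\mid G,\sigma)\ge m\log\big[(dn)^2\,(q_k(x,y)-O(\gamma))\,(q_k(x',y')-O(\gamma))\big].
\]
A switching changes the types of boundedly many half-edges. So at most $dn(q_k(x,y')+O(\gamma))$ half-edges have type $(x,y')$ in $G'$. The half-edge $h_j$ is one of them, unless one of the two edges of the $j$-th switching is near a short cycle or near another listed edge. That has probability $O(\gamma)$.

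We bound the entropy of $h_j$ by its cross-entropy with respect to the law that gives weight $1$ to these half-edges and weight $\gamma$ to all others. This yields
\[
H(h_j\mid G',\sigma)\le\log\big[dn\,(q_k(x,y')+O(\gamma))\big]+O(\gamma\log(1/\gamma)).
\]
The same holds for $h_j'$ with the type $(x',y)$. By \eqref{cross}, if $\gamma$ is small then the conditional entropy increases by at least $am$.

Conditioning on whether the pair is good changes an entropy by at most $\log2$. Therefore
\[
\mathcal H(G_n',\sigma_n)\ge\mathcal H(G_n,\sigma_n)+a\gamma-o(1).
\]
Finally, apply the same operation to the sequence of Lemma~\ref{basic}(i) with $\mathcal H\to f(X)$. That sequence is tree-like, because $f(X)\ge s$. The result converges to the same $X'$, so Lemma~\ref{basic}(i) gives $f(X')\ge f(X)+a\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{A}]
Let $\mathcal S$ be the set of pairs $(c,X')$, with $c\ge0$, that have the following two properties.
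\begin{itemize}
\item $p_r(X')=p_r(X)$ and $c+16\sqrt{\Delta(X')}\le16\sqrt{\Delta(X)}$.
\item There are $G_n'$, coupled with $(G_n,\sigma_n)$, such that $\dist(G_n,G_n')\le c+o(1)$ surely, $(G_n',\sigma_n)\to X'$, and $\liminf\mathcal H(G_n',\sigma_n)\ge s$.
\end{itemize}
This set contains $(0,X)$. The first condition is closed because $\Delta$ is lower semicontinuous. The second is closed by a diagonal argument. So $\mathcal S$ is compact, and some $(c,X')\in\mathcal S$ minimises $\Delta(X')$. Write $\Delta'=\Delta(X')\le1$.

Suppose that $\Delta'>0$, and put $a=\frac12\sqrt{\Delta'/d}$. Then $(e^a-1)^2<\Delta'/d$, so by Lemma~\ref{lsi} we may apply Lemma~\ref{switch} to $(G_n',\sigma_n)$. We obtain a process $X''$ with $\Delta(X'')\le\Delta'-a\gamma$. Hence
\[
16\big(\sqrt{\Delta'}-\sqrt{\Delta(X'')}\big)\ge\frac{8a\gamma}{\sqrt{\Delta'}}=\frac{4\gamma}{\sqrt d}\ge\frac{4\gamma}d .
\]
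Thus $(c+4\gamma/d,X'')\in\mathcal S$, which contradicts minimality. So $\Delta'=0$. Moreover $I_k(X')=0$ for all $k$, since otherwise Lemma~\ref{switch} would produce a process with $\Delta<0$.

Under $X'$, the two sides of the edge of $h$ are therefore independent given $\sigma^{(r)}(h)$. The refined colours on either side are functions of that side and of $\sigma^{(r)}(h)$. So the refined process has the same conditional independence. Consequently, given the refined colours at the root, the $d$ attached half-trees are independent, and the law of each depends only on the colour of the edge leading to it. By the symmetry between $h$ and $Gh$, these laws satisfy the recursion that defines the $\Lambda_a$. The refined process is thus $Y(p_r,\nu_r)$.
\end{proof}

\section{The entropy cost of a Markov colouring}\label{secB}

We prove Proposition~\ref{B}. Let $\pi_0$ be a fixed point of $\Phi$ with $\mathcal B(\pi_0)=\beta$, and let $\pi_t$ be given by Lemma~\ref{mono}. The function $t\mapsto\chi(\pi_t)$ is increasing. Fix a small $t>0$ at which it is continuous.

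Let $W$ denote the colouring of the tree under $Y(p,\nu)$. \emph{Reveal} each vertex independently with probability $t$. For a half-edge $g=(v,i)$, let $S_g$ record the port $i$, whether $v$ is revealed, and if so $W(v)$.

The \emph{children} of $(v,i)$ are the half-edges $G(v,j)$ with $j\ne i$. This organises the half-tree behind $h$ into levels, with $h$ at level $0$. Let $\mathcal F_k$ be generated by the variables $S_g$ and the vertex colours at levels less than $k$, together with the colours $W(g)$ at level $k$.

Given points $x_g$ of the simplex at level $k$, define $x_g$ at the lower levels recursively. If the vertex of $g=(v,i)$ is revealed, put $x_g=\delta_{W(g)}$. Otherwise apply $y_{i,[d]\setminus i}$ to the values at the children. Call the value at $h$ so obtained $\BP_k(x)$. Bayes' rule gives the following.

\begin{quote}
$(*)$ Suppose that, given $\mathcal F_k$, we have independent observations of the level-$k$ colours through a channel $\rho$, with posteriors $x_g$. Then $\BP_k(x)$ is the posterior of $W(h)$ given these observations and the $S_g$ at levels less than $k$. Its law is $\Phi_t^k\rho$.
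\end{quote}

\subsection*{Step 1. The fixed point is a function of the marked tree}

Let $\xi_g$ be independent outputs of $\pi_t$ on the level-$k$ colours. Put
\[
M^k=\BP_k(\xi),\qquad\bar M^k=\E[M^k\mid\mathcal F_k],\qquad v_k=\E\|M^k-\bar M^k\|^2 .
\]
We claim that $v_k\to0$.

Reveal in addition an independent set of vertices of density $\gamma$, and put $t'=t+\gamma(1-t)$. Let $\tilde M^k$ be computed from the same $\xi$ using all the revealed vertices. Its law is $\Phi_{t'}^k\pi_t\preceq\pi_{t'}$. By \eqref{pyth},
\[
\E\|M^k-\tilde M^k\|^2\le\chi(\pi_{t'})-\chi(\pi_t).
\]

Index level $k$ by $[d-1]^k$. Let $U$ be the set of its half-edges that are not separated from $h$ by a vertex of the additional set. Then $U$ is independent of $(\mathcal F_k,\xi)$, and $\P(g\in U)=(1-\gamma)^k$. Given $\mathcal F_k$ and the additional set, $\tilde M^k$ is a function of $(\xi_g)_{g\in U}$.

Conditionally on $\mathcal F_k$, let $M^k=\sum_BM_B$ be the Hoeffding decomposition with respect to the independent variables $\xi_g$. Every $M_B$ with $B\not\subset U$ is orthogonal to the functions of $(\xi_g)_{g\in U}$. Hence
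\[
\E\|M^k-\tilde M^k\|^2\ge\sum_{B\ne\emptyset}\P(B\not\subset U)\,\E\|M_B\|^2\ge\big(1-(1-\gamma)^k\big)v_k .
\]
Let $k\to\infty$ and then $\gamma\to0$. Continuity at $t$ proves the claim.

For $l>k$, consider the values at level $k$ in the computation of $M^l$. Given $\mathcal F_k$, they are independent outputs of $\Phi_t^{l-k}\pi_t=\pi_t$. So $\E[M^l\mid\mathcal F_k]=\bar M^k$, and $\bar M^k$ is a bounded martingale. Its limit $M_h$ is a measurable function of the half-tree behind $h$, marked with its revealed vertices. By the claim, $M^k\to M_h$ in $L^2$.

Define $M_g$ for every half-edge $g$ by the same function. Passing to the limit shows that $M_h$ is an output of $\pi_t$ on $W(h)$, and that almost surely
\begin{equation}\label{rec}
M_h=\BP_k\big((M_g)_{g\text{ at level }k}\big)\qquad\text{for all }k .
\end{equation}

\subsection*{Step 2. Rounded values determine the exact ones}

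Partition the simplex into finitely many Borel cells of small diameter. Let $C_g$ be the cell that contains $M_g$, and let $\rho\preceq\pi_t$ be the channel $W(h)\mapsto C_h$. We claim that if the cells are small enough, then
\begin{equation}\label{dom}
\Phi\pi_t\preceq\Phi_t\rho .
\end{equation}

Let $Z$ consist of the port of $h$ and the $M_g$ at its children. Let $Z'$ be the function of $Z$ obtained by replacing each $M_g$ with $C_g$. These observations of $W(h)$ have channels $\Phi\pi_t$ and $\Phi\rho$. Call their posteriors $y$ and $y'$.

The posterior associated with a cell lies in the closed convex hull of that cell. Also $\psi x\ge\min\psi>0$ on the simplex. So rounding changes each factor $(\psi x_j)(w_j)$ by a ratio close to one. For small cells we therefore have $(1-t)y'(a)\le y(a)$ for all $a$.

Given $Z'$, draw $\tilde Z$ from the conditional law of $Z$ given $Z'$. Then
\[
(1-t)\,\P(\tilde Z\in dz\mid W(h)=a)=(1-t)\frac{y'(a)}{q(a)}\,\P(Z\in dz)\le\P(Z\in dz\mid W(h)=a).
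\]
The difference of the two sides is a measure of mass $t$. We can now simulate $Z$ from the channel $\Phi_t\rho$. When that channel shows $Z'$, we output $\tilde Z$. When it reveals $a$, we sample from the normalised difference. This proves \eqref{dom}.

It follows that $\pi_0=\Phi\pi_0\preceq\Phi\pi_t\preceq\Phi_t\rho\preceq\pi_t$. Hence $\Phi_t^{k-1}\pi_0\preceq\Phi_t^k\rho\preceq\pi_t$, and so $\chi(\Phi_t^k\rho)\to\chi(\pi_t)$.

Consider the finite-valued observation
\[
Z_h^k=\big((S_g,C_g):\ g\text{ at levels }0,\dots,k\text{ behind }h\big),
\]
and let $\rho_k$ be its channel. We draw two conclusions.
\begin{enumerate}
\item[(I)] $M_h$ is almost surely a function of $S_h$ and the pairs $(S_g,C_g)$ at levels at least $1$. Indeed, consider the posterior of $W(h)$ given the $S_g$ at levels less than $k$ and the $C_g$ at level $k$. By $(*)$, \eqref{rec} and \eqref{pyth}, its mean square distance from $M_h$ is $\chi(\pi_t)-\chi(\Phi_t^k\rho)$, which tends to $0$.
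\item[(II)] $\rho_k\to\pi_t$. Indeed, $Z_h^k$ contains the data used in (I). By \eqref{rec}, it is a function of the $S_g$ at levels at most $k$ and the $M_g$ at level $k+1$, and given those the posterior is $M_h$. So the posterior given $Z_h^k$ tends to $M_h$ in $L^2$.
\end{enumerate}

\subsection*{Step 3. A colouring with small first moment}

Colour each half-edge $g$ by $\tau(g)=(Z_g^k,Z_{Gg}^k)$. Since $\tau(Gg)$ is $\tau(g)$ reversed, the statistics of $\tau$ have
\[
F=H(\tau(o))-\tfrac d2H(\tau(h)).
\]
Let $P$ be the law of $Z_h^k$. The pair $\tau(h)$ has density $z_e$ with respect to $P\otimes P$, where $z_e$ is evaluated at the two posteriors. Hence
\[
H(\tau(h))=2H(P)-\mathcal E(\rho_k,\rho_k).
\]
Similarly, the vector $\mathbf Z=(Z^k_{G(o,j)})_{j\in[d]}$ has density $z_{[d]}$ with respect to $P^{\otimes d}$, and the average of its $d$ marginals is $P$. Hence
\[
H(\mathbf Z)=d\,H(P)-V_{[d]}(\rho_k).
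\]
Let $S$ record whether $o$ is revealed, and if so $W(o)$. Then $\tau(o)$ is determined by $\mathbf Z$, $S$ and the cells $C_{(o,i)}$. By (I) and martingale convergence, $H(C_{(o,i)}\mid S,\mathbf Z)\to0$ as $k\to\infty$. Using (II) and Lemma~\ref{mono}, we get
\[
F\le-\mathcal B(\rho_k)+H(S)+o_k(1)\le-\beta+Ct+H(S)+o_k(1).
\]

Fix $\eta>0$. Since $H(S)\to0$ as $t\to0$, we can choose $t$, then the cells, and then $k$, so that $F<-\beta+\eta$. The colour $\tau(h)$ is a finite-valued measurable function of the marked tree. It can therefore be approximated in probability by a rule of finite radius with the same alphabet. As $F$ is continuous, some such rule still has $F<-\beta+\eta$.

To bound $\liminf\KL(G_n)/n$, we may pass to a subsequence with $\KL(G_n)=O(n)$. Then $G_n$ is tree-like. Apply the rule to $(G_n,W_n)$, with independently revealed vertices. By the law of large numbers, whp $G_n$ has a colouring, in a fixed finite alphabet, whose statistics satisfy $F<-\beta+\eta$. By \eqref{count}, the probability that $\G_n$ has such a colouring is at most $e^{-n(\beta-\eta)+O(\log n)}$. Now \eqref{dp} gives $\liminf\KL(G_n)/n\ge\beta-\eta$. This proves Proposition~\ref{B}. \qed

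\section{The cavity bound}\label{secC}

We prove Proposition~\ref{C}. Fix $\alpha\in(0,1)$ and put $K=d/\min_aq(a)$. Until the last step $n$ is arbitrary, and $G$ is a \emph{partial} matching with $m=\alpha dn/2+O(1)$ edges. Unmatched half-edges are called \emph{cavities}.

For $W\in(\supp p)^n$, let $\hat p,\hat\nu,\hat c,\hat q$ be the empirical colour laws of the vertices, oriented edges, cavities and half-edges. Call $(\hat p,\hat\nu,\hat c)$ the \emph{profile} of $(G,W)$. The \emph{planted law} $P_{n,m}$ gives $(G,W)$ probability proportional to
\[
\operatorname{wt}(G,W)=e^{-Kn\|\hat q-q\|^2}\prod_vp(W(v))\prod_{\{g,h\}\in G}\psi(W(g),W(h)).
\]
Let $Z(G)=\sum_W\operatorname{wt}(G,W)$, and let $\bar Z$ be its average over uniform $G$.

\subsection*{Step 1. The profile concentrates}

Put $\alpha_n=2m/(dn)$, so that $\hat q=\alpha_n\hat\nu_1+(1-\alpha_n)\hat c$, where $\hat\nu_1$ is the marginal of $\hat\nu$. Given $W$, a uniform $G$ produces an attainable pair $(\hat\nu,\hat c)$ with probability
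\[
\exp\{mH(\hat\nu)+(dn-2m)H(\hat c)-dnH(\hat q)+O(\log n)\}.
\]
So an attainable profile contributes $e^{n\Xi+O(\log n)}$ to $\bar Z$, where
\[
\Xi=-D(\hat p\|p)-\tfrac{\alpha_nd}2D(\hat\nu\|\nu)-(1-\alpha_n)d\,D(\hat c\|q)+\big[d\,D(\hat q\|q)-K\|\hat q-q\|^2\big].
\]
The bracket is nonpositive by the choice of $K$.

Some attainable profile is within $O(1/n)$ of $(p,\nu,q)$: round the vertex counts and the edge counts, and give the remaining half-edges to the cavities. Hence $\bar Z=n^{O(1)}$. Call a profile \emph{central} if it is within $n^{-2/5}$ of $(p,\nu,q)$. By Pinsker's inequality,
\begin{equation}\label{central}
P_{n,m}(\text{the profile is not central})\le e^{-\Omega(n^{1/5})}.
\end{equation}

\subsection*{Step 2. Pinning}

Fix an integer $\Theta$, and let $\theta$ be uniform on $\{0,\dots,\Theta-1\}$ and independent of $(G,W)$. We observe
\[
\mathcal O=(\theta,G,W(1),\dots,W(\theta)).
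\]
Let $L(\mathcal O)$ be its likelihood ratio with respect to the law in which $G$ is uniform and the pinned colours are independent with law $p$. Explicitly, $\bar ZL$ is the expectation of $e^{-Kn\|\hat q-q\|^2}\prod\psi$ over independent colours of law $p$ at the unpinned vertices. So $|\log L|=O(n)$, and changing one edge or one pinned value changes $\log L$ by $O(1)$. Put
\[
\mathcal K(n,m)=\E\log L\ \ge\ \KL(G).
\]

The planted law is invariant under permutations of the vertices. For distinct vertices $v_0,\dots,v_j>\Theta$, this invariance and the chain rule give
\begin{align*}
I\big(W(v_0);(W(v_i))_{i=1}^j\mid\mathcal O\big)&=\frac1\Theta\sum_{l<\Theta}I\big(W(l+1);(W(v_i))_{i=1}^j\mid G,W(1),\dots,W(l)\big)\\
&\le\frac{jd\log|A|}\Theta .
\end{align*}
The cavities form a fixed positive fraction of all half-edges. Pinsker's inequality therefore yields the following.

\begin{quote}
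$(**)$ Suppose that $\Theta\to\infty$ and $\Theta/n\to0$. Take any fixed number of uniformly chosen cavities. Then the posterior law of their colours given $\mathcal O$ is at expected total variation distance $o(1)$ from the product of its marginals.
\end{quote}

\subsection*{Step 3. Adding a vertex and edges}

From now on $m=\lfloor\alpha dn/2\rfloor-d$. Let $n'\in\{n,n+1\}$ and $m+d\le m'\le m+3d$. A uniform partial matching with parameters $(n',m')$ arises from one with parameters $(n,m)$ by the following random extension $\xi$.

If $n'=n+1$, first choose, with the appropriate law, which ports of the new vertex are cavities, which form loops, and which are joined to old vertices. Call the last set $J$, and join its ports to distinct uniform cavities. A loop has probability $O(1/n)$. The law of $J$ is exchangeable, and in the limit $J$ contains each port independently with probability $\alpha$. If $n'=n$, put $J=\emptyset$. In both cases, finish by adding uniform edges between the remaining old cavities until there are $m'$ edges.

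Apply $\xi$ to $(G,W)\sim P_{n,m}$, and give the new vertex, if there is one, an independent colour $w\sim p$. Let $R$ be the ratio of the new weight to the old one, omitting the factor $p(w)$. It is bounded above and below by positive constants. Reweighting by $R/\E R$ turns the law of the extended pair into $P_{n',m'}$. The new likelihood ratio is $L\zeta$, where $\zeta=\E[R\mid\mathcal O,\xi]/\E R$. Thus
\[
\mathcal K(n',m')-\mathcal K(n,m)=\E[\zeta\log\zeta]+\operatorname{Cov}(R,\log L)/\E R .
\]
We show that for fixed $\Theta$, as $n\to\infty$,
\begin{equation}\label{inc}
\E R\to1,\qquad\mathcal K(n',m')-\mathcal K(n,m)=\E[\zeta\log\zeta]+o(1).
\end{equation}

First, $\E[R\mid\theta,G,W]$ depends only on the profile, and on central profiles it equals $1+O(n^{-4/5})$. To see this, average over the chosen cavities. Up to an error $O(1/n)$, an edge between old cavities contributes the factor $z_e(\hat c,\hat c)=1+O(\|\hat c-q\|^2)$. Up to an error $O(n^{-4/5})$, the new vertex contributes
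\[
1+\sum_{j\in J}\big(\psi(\hat c-q)\big)(w_j)-2K\Big\langle\hat q-q,\ \frac1d\sum_i\delta_{w_i}-q\Big\rangle .
\]
Both linear terms have mean zero. This is because $J$ is exchangeable, the laws of the $w_i$ average to $q$, and $\sum_aq(a)\psi(a,b)=1$.

Second, $\E[\log L\mid\text{profile}]$ varies by $O(n^{3/5})$ over central profiles. Given its profile, $(G,W)$ is uniform, and it can be generated as follows. Fix a list of coloured vertices, and a list of coloured edges and cavities, with the right counts. For each colour, take a uniform bijection between the half-edges of that colour in the two lists. Then permute the vertices uniformly. For two central profiles the lists can be chosen to agree outside $O(n^{3/5})$ places. By the restriction coupling, the bijections can also be made to agree outside $O(n^{3/5})$ places. The two values of $\log L$ then differ by $O(n^{3/5}+\Theta)$.

These two facts and \eqref{central} show that the covariance is $O(n^{-1/5})$, and \eqref{inc} follows.

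\subsection*{Step 4. The increments are Bethe values}

Let $b=\limsup_n\KL(G)/n$ under $P_{n,m}$. Let $\kappa_n$ be the value at $\alpha dn/2$ of the piecewise linear interpolation of $m'\mapsto\mathcal K(n,m')$. Since $\E[\zeta\log\zeta]\ge0$, we have $\KL(G)\le\kappa_n+o(1)$. So for every $\Theta$,
\[
b\le\limsup_n(\kappa_{n+1}-\kappa_n).
\]
Choose $n=n(\Theta)\ge\Theta^2$ so that $\kappa_{n+1}-\kappa_n\ge b-1/\Theta$ and the errors in \eqref{inc} are at most $1/\Theta$. Let $\Theta\to\infty$.

Let $\hat\pi$ be the empirical law, over the cavities, of the posterior marginals given $\mathcal O$. Along a subsequence, $\hat\pi$ converges in law to a random measure $\pi$. The mean of $\hat\pi$ is $\E[\hat c\mid\mathcal O]$, so $\pi\in\Pi$ almost surely by \eqref{central}.

On central profiles the change in the penalty tends to $0$. So by $(**)$, up to an error that vanishes in $L^1$,
\begin{equation}\label{prod}
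\zeta=z_J\prod_{\text{new edges between old cavities}}z_e .
\end{equation}
The arguments are the posterior marginals of the chosen cavities, which are asymptotically independent samples from $\hat\pi$. In the limit each factor has mean one. Hence \eqref{inc} gives
\begin{align*}
\mathcal K(n,m')-\mathcal K(n,m)&=(m'-m)\,\E\,\mathcal E(\pi,\pi)+o(1),\\
\mathcal K(n+1,m')-\mathcal K(n,m)&=\E V_J(\pi)+(m'-m-\alpha d)\,\E\,\mathcal E(\pi,\pi)+o(1).
\end{align*}
Interpolating in $m'$ and subtracting, we obtain
\begin{equation}\label{bb}
b\le\E\big[V_J(\pi)-\tfrac{\alpha d}2\mathcal E(\pi,\pi)\big]\le\E\,\mathcal B(\pi)+C(1-\alpha),
\end{equation}
where $C$ does not depend on $\alpha$.

It remains to show that $\pi\preceq\Phi\pi$. Take $n'=n+1$ and $m'=m+d$. Let $\E'$, $x'_h$ and $\hat\pi'$ denote the expectation, the posterior marginals, and their empirical law over the cavities, in the extended planted model. Apply $(**)$ to the cavities used by $\xi$ together with one further uniform cavity. It shows that the marginal of the further cavity changes by $o(1)$ in probability. So the distance between $\hat\pi'$ and $\hat\pi$ tends to $0$ in probability.

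Let $u$ and $g$ be continuous functions, on measures and on the simplex respectively. The unpinned vertices are exchangeable, and there are $(1-\alpha)dn+O(1)$ cavities. Hence
\[
\E'\Big[u(\hat\pi')\int g\,d\hat\pi'\Big]=\frac1{(1-\alpha)d}\,\E'\Big[u(\hat\pi')\sum_{i\notin J}g\big(x'_{(n+1,i)}\big)\Big]+o(1).
\]
By $(**)$ we also have $x'_{(n+1,i)}=y_{i,J}+o(1)$ in probability. Using the density \eqref{prod} and passing to the limit, we get
\[
\E\Big[u(\pi)\int g\,d\pi\Big]=\E\Big[u(\pi)\int g\,d(\Phi^{(\alpha)}\pi)\Big],
\]
where
\[
\int g\,d(\Phi^{(\alpha)}\pi)=\frac1d\sum_i\E_J\Big[\int z_J\,g(y_{i,J})\,d\pi^{\otimes J}\ \Big|\ i\notin J\Big].
\]
Since $u$ and $g$ are arbitrary, $\pi=\Phi^{(\alpha)}\pi$ almost surely. The channel $\Phi^{(\alpha)}\pi$ arises from the observation defining $\Phi\pi$ by discarding each of the $d-1$ outputs with probability $1-\alpha$. Hence $\pi\preceq\Phi\pi$. By \eqref{sub} and \eqref{bb},
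\begin{equation}\label{klb}
\limsup_n\KL(G)/n\le\beta+C(1-\alpha).
\end{equation}

\subsection*{Step 5. Counting colourings}

The planted law of $G$ has density $Z(G)/\bar Z$ with respect to the uniform law. So $Z(G)\ge\bar Z/n$ whp. By \eqref{central}, whp the colourings with central profile carry at least half of $Z(G)$. Each of them has weight at most
\[
\exp\{-nH(p)+mD(\nu\|q\otimes q)+o(n)\}\le e^{-nF(p,\nu)+o(n)} .
\]
Hence whp there are at least $e^{nF(p,\nu)-o(n)}$ of them.

Now let $dn$ be even, and match the cavities uniformly. This does not increase $\KL$, and it moves the edge statistics by at most $1-\alpha$. Take $\alpha$ close to $1$. Then the completed matching has the property in Proposition~\ref{C} whp, and \eqref{dp} and \eqref{klb} give the required probability bound. \qed

\section{Proofs of the main results}

Let $\mathcal T$ be the set of processes that satisfy the conditions of Theorem~\ref{crit}. By condition (a) it is closed, and hence compact.

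\begin{corollary}\label{var}
The set $\{\mathcal L(\G_n,\sigma):\sigma\}$ converges in probability to $\mathcal T$ in the Hausdorff metric. For every continuous function $\Psi$ on processes,
\[
\frac1n\log\sum_\sigma e^{n\Psi(\mathcal L(\G_n,\sigma))}\longrightarrow\max\{f(X)+\Psi(X):\ \beta_r(X)\to0\}\qquad\text{in probability.}
\]
\end{corollary}

\begin{proof}
If $X\notin\mathcal T$, then whp some fixed ball around $X$ contains no $\mathcal L(\G_n,\sigma)$. If $X\in\mathcal T$ and $\eta>0$, then every sufficiently small ball around $X$ whp accounts for between $e^{n(f(X)-\eta)}$ and $e^{n(f(X)+\eta)}$ colourings, by Theorem~\ref{crit}(c) and \eqref{first}. Cover the compact space of processes by finitely many such balls of small radius. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We group the vertices into identical blocks and treat each block as one vertex with labelled ports. Fix a large integer $L$. A \emph{block} consists of $2\lfloor L\mu(j)\rfloor$ vertices of degree $j$, for each $j\ge0$. It has finitely many vertices, say $b$, and an even number $d\ge2$ of half-edges.

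For large $n$ the vertex set contains $N=\lfloor(1-1/L)n/(2L)\rfloor$ disjoint blocks. By \eqref{deg}, they miss at most $\eta_Ln$ vertices and half-edges, where $\eta_L\to0$ as $L\to\infty$. Number the half-edges of every block in the same way. The configuration model $\Gamma_n^L$ on the union of the blocks is then a deterministic function of $\G_N$.

Take $A=[k]^b$, and read the colours of the vertices of a block from its first half-edge. Every vertex colouring $c$ of $\Gamma_n^L$ arises from exactly $|A|^{(d-1)N}$ colourings $\sigma$. Since $\G_N$ is tree-like, $P_\ell(\Gamma_n^L,c)$ equals a fixed continuous function of $\mathcal L(\G_N,\sigma)$, up to an error that tends to $0$ in probability uniformly in $\sigma$.

Corollary~\ref{var} therefore gives (i) and (ii) for $\Gamma_n^L$, with limits that depend on the degrees only through $\mu$ and $L$. The Hausdorff distance to the limit set and the quantity in (ii) are Lipschitz functions of $\G_N$. By \eqref{az}, deviations have exponentially small probability.

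By the restriction coupling, $\Gamma_n$ and $\Gamma_n^L$ can be coupled so that they differ at $O(\eta_L)n$ vertices and edges. Assumption \eqref{deg} makes the degrees uniformly integrable. That is, for each $\varepsilon>0$ there is $\eta>0$ such that any $\eta n$ vertices have total degree at most $\varepsilon n$. Iterating this $\ell$ times, we see that all but $\eta_L'n$ vertices have the same ball of radius $\ell$ in both graphs, where $\eta_L'\to0$.

So, for large $n$, the sets $Q_{\ell,k}$ of the two graphs are surely within $O(\eta_L')$ of each other, and so are the quantities in (ii). Their limits are therefore Cauchy in $L$. The nonempty compact subsets of a complete metric space form a complete space. Letting $L\to\infty$ gives (i) and (ii) for $\Gamma_n$, with exponential bounds.

If $\sum_jj^2\mu_n(j)$ is bounded, then $\Gamma_n$ is simple with probability bounded away from zero \cite{Jan}. Conditioned on being simple it is uniform, so the results transfer. Finally, $G(n,\lambda/n)$ is uniform given its degrees. In probability, these degrees satisfy \eqref{deg} with a Poisson limit and have a convergent second moment. Condition on the degrees and pass to almost surely convergent subsequences.
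\end{proof}

\begin{proof}[Proof of Corollary~\ref{bis}]
For a law $P$ of two-coloured balls of radius one, let $\operatorname{cut}(P)$ be half the expected number of edges from the root to the other colour. By uniform integrability of the degrees, this function is uniformly continuous on the sets that occur. For the same reason, recolouring $o(n)$ vertices changes a cut by $o(n)$. So the normalised minimum bisection converges to
\[
\min\{\operatorname{cut}(P):\ P\in Q_{1,2}(\mu),\ P(\text{the root has colour }1)=1/2\}.
\]
For the partition function, write the logarithm of the weight as a sum over vertices, and omit the terms of the vertices of degree greater than $D$. Theorem~\ref{main}(ii) applies to the truncated sum. The normalised error tends to $0$ as $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ent}]
Suppose that $\overline h(\omega)>-\infty$. Let $X$ be obtained from $\omega$ by giving each half-edge the colour of its vertex and assigning the ports uniformly and independently. A random simple regular graph with uniform ports has the law of $\G_n$ conditioned on an event whose probability is bounded below. So $X$ satisfies condition (a) of Theorem~\ref{crit}.

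Address the vertices of the tree by ordering children according to their ports. Because $\omega$ is invariant, the colours are then independent of the ports. Let $a_k=\sum_{j<k}(d-1)^j$. The ports contribute $d\,a_k\log d$ to $H(p_k)$ and $2a_k\log d$ to $H(q_k)$, and these contributions cancel in $F_k$. Hence $F_k(X)=\Sigma_{k+1}(\omega)$, and $f(X)=\Sigma(\omega)$.

By Theorem~\ref{crit}(c), whp there are at least $e^{n(\Sigma(\omega)-\eta)}$ colourings within $\delta$ of $X$. For small $\delta$, each of them is constant on the ports of almost every vertex. Reading the colour at port $1$ is therefore an at most $e^{\eta n}$-to-one map to vertex colourings that approximate $\omega$. This remains true whp after conditioning on simplicity. Thus $\underline h(\omega)\ge\Sigma(\omega)\ge\overline h(\omega)$.
\end{proof}

\paragraph{Scope.}
The proof gives no rate of convergence and no closed form for constants such as the minimum bisection ratio. Local-global convergence ignores $o(n)$ violated constraints, so we make no claim about exact satisfiability or exact colourability.

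\end{document}
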